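\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\mathbf n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\fN}{\mathfrak N}
\newcommand{\lay}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title[Leaky dielectric limit]{Leaky dielectric limit of the two-phase Nernst-Planck-Stokes system}
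\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the Taylor-Melcher leaky dielectric model, with surface charge convection, from the Nernst-Planck-Stokes system for two immiscible liquids with a free interface in three dimensions. For small Debye length $\ve$, the solution exists on any compact time interval on which the leaky dielectric solution is smooth. The interface, the velocity and the potential converge at rate $\ve$, and the electric field converges in $L^\infty((0,T);L^2)$ at the optimal rate $\ve^{1/2}$. The shape of the drops, the number of species and the size of the data are arbitrary. The proof constructs a nonlinear, nonequilibrium Debye layer on the moving interface.
\end{abstract}
\maketitle

\noindent{\bf Keywords:} Nernst-Planck-Stokes system; leaky dielectric model; free interface; Debye layer.

\noindent{\sl AMS Subject Classification (2020):} 35Q35; 35B25; 35R35; 76W05.

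\section{Introduction}

The two-phase Nernst-Planck-Stokes system governs ions dissolved in two immiscible viscous liquids. The ions diffuse, migrate and cross the interface, while the Maxwell stress and surface tension move the liquids. Our aim is to justify its limit as the Debye length $\ve$ tends to zero.

Let $\Omega\subset\R^3$ be a smooth bounded domain. The drops initially fill a smooth open set $\Omega_-\Subset\Omega$. We put $\Gamma=\p\Omega_-$ and $\Omega_+=\Omega\setminus\overline{\Omega_-}$. These sets are carried by the flow $X$ of the velocity $u$ to $\Omega_\pm(t)$ and $\Gamma(t)$. In the sense of distributions in $(0,T)\times\Omega$, the system reads
\begin{subequations}\label{NPS}
\begin{gather}
\p_tc_i+\dive(uc_i)=\ve\dive\Bigl(D_i\bigl(\ve k_i\na\tfrac{c_i}{k_i}+\lambda z_ic_i\na\Phi\bigr)\Bigr)+\sum_j\alpha_{ij}(n_in_j-c_ic_j),\label{NPSa}\\
-\dive(\kappa\na\Phi)=\rho:=\frac1{\ve\lambda}\sum_iz_ic_i,\label{NPSb}\\
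-\dive\bigl(\mu(\na u+\na u^T)-p\Id+\kappa\na\Phi\otimes\na\Phi\bigr)=\gamma H\n\,\delta_{\Gamma(t)},\qquad\dive u=0.\label{NPSc}
\end{gather}
\end{subequations}
Here $c_i$, $1\le i\le m$, is the concentration of a species of valence $z_i\ne0$, and $\Phi$ is the potential. The pressure $p$ includes the isotropic part of the Maxwell stress. The unit normal $\n$ points into $\Omega_+(t)$, $H\n$ is the mean curvature vector, and $\gamma>0$ is the surface tension. The functions $u$, $\Phi$ and $c_i/k_i$ have no jump across $\Gamma(t)$.

The viscosity $\mu$, permittivity $\kappa$, diffusivities $D_i$, solubilities $k_i$ and bulk concentrations $n_i$ are positive and constant in each phase, and $\sum_iz_in_i=0$. The recombination rates $\alpha_{ij}=\alpha_{ji}\ge0$ are constant in each phase and vanish unless $z_i+z_j=0$. Strong electrolytes correspond to $\alpha=0$, and weak ones to $\alpha\neq0$.

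The units of length, time and field are the size of the drops, the charge relaxation time and the applied field. Thus $\ve$ is the relative Debye length, and $\mu^{-1}$ and $\gamma^{-1}$ measure the electric Reynolds and capillary numbers. The parameter $\lambda$ is the applied voltage across one Debye length, in thermal units. We let $\lambda$ and $k_i$ vary with $\ve$, subject to
\begin{equation}\label{par}
0<\lambda\le\Lambda,\qquad|\log(n_i/k_i)|\le\Lambda\lambda
\end{equation}
for an arbitrary fixed $\Lambda$. All other parameters are fixed.

For a smooth function $W(t,x)$ we impose
\begin{equation}\label{bc}
u=0,\qquad c_i=n_i,\qquad\Phi=W\qquad\text{on }\p\Omega.
\end{equation}
Fix $h>0$ such that the $4h$-neighborhoods of $\Gamma$ and $\p\Omega$ are disjoint and tubular. Near $\Gamma$ write $y=y'+s\nu(y')$, where $y'\in\Gamma$ and $\nu=\n|_{t=0}$. Let $\eta\in C_c^\infty((-h,h);[0,1])$ equal $1$ near $0$, and let $L^2_\omega=L^2(\R,e^{2\omega|\xi|}d\xi)$ for some $\omega>0$. The initial data are
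\begin{equation}\label{ic}
c_i(0,y)=n_i+\lambda\eta(s)b_i(y',s/\ve),\qquad b_i\in C^\infty(\Gamma;L^2_\omega),\quad n_i+\lambda b_i\ge0.
\end{equation}
The choice $b_i=0$ describes two neutral liquids brought into contact at $t=0$.

In applications, \eqref{NPS} is usually replaced by the leaky dielectric model of Taylor and Melcher \cite{T,MT}. In that model each liquid is a neutral Ohmic conductor and all the charge sits on the interface; see the review \cite{Sa}. The problem of deriving it from ion transport goes back to Baygents and Saville \cite{BS}. Schnitzer and Yariv \cite{SY} treated strong fields, $\ve\ll\lambda\ll1$, in a scaling where charge convection is negligible. Mori and Young \cite{MY} obtained the model for weak electrolytes when there is no Galvani potential, that is, no equilibrium voltage jump between the liquids. These derivations use formal matched expansions. Rigorous quasi-neutral limits such as \cite{Li,WXM,ZZ} concern one phase in a fixed domain. We know of no convergence theorem for the leaky dielectric limit.

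Formally, \eqref{NPSa} and $c_i\approx n_i$ give $\p_t\rho+\dive(u\rho)\approx\dive(\sigma\na\Phi)$, with conductivity $\sigma=\sum_iz_i^2D_in_i$. The leaky dielectric model for $(\bar u,\bar p,\bar\Phi,q)$, with flow $\bar X$ and interface $\bar\Gamma(t)$, accordingly consists of \eqref{NPSc}, the conditions \eqref{bc} on $\bar u$ and $\bar\Phi$, and
\begin{equation}\label{TM}
\left\{\begin{aligned}
&-\dive(\kappa\na\bar\Phi)=q\,\delta_{\bar\Gamma(t)},\\
&\p_t(q\,\delta_{\bar\Gamma(t)})+\dive(\bar uq\,\delta_{\bar\Gamma(t)})=\dive(\sigma\na\bar\Phi),\\
&q|_{t=0}=q_0:=\sum_iz_i\int_\R b_i\,d\xi.
\end{aligned}\right.
\end{equation}
We call a solution smooth if $\bar X$, $\bar p\circ\bar X$ and $\bar\Phi\circ\bar X$ are $C^\infty$ on $[0,T]\times\overline{\Omega_\pm}$. Proposition \ref{local} shows that such a solution exists for some $T>0$.

The main result is the following.

\begin{thm}\label{thm1}
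Let the leaky dielectric model have a smooth solution on $[0,T]$, and let $\Lambda>0$. There exist $\ve_0,C>0$ with the following property. For $\ve\le\ve_0$ and all $\lambda,k_i$ satisfying \eqref{par}, the problem \eqref{NPS}, \eqref{bc}, \eqref{ic} has a solution on $[0,T]$ with $c_i^\ve\ge0$. It is unique in the class \eqref{class}, up to adding a function of time to the pressure, and
\begin{gather}
\begin{split}
\|X^\ve-\bar X\|_{L^\infty_T(L^\infty)}&+\|X^\ve-\bar X\|_{L^\infty_T(H^{7/2}(\Gamma))}\\
&+\|\Phi^\ve-\bar\Phi\|_{L^\infty_T(L^\infty)}+\|u^\ve-\bar u\|_{L^2_T(L^\infty)}\le C\ve,
\end{split}\label{rate1}\\
\begin{split}
\|\na\Phi^\ve-\na\bar\Phi\|_{L^\infty_T(L^2)}&+\|\na u^\ve-\na\bar u\|_{L^2_T(L^2)}+\lambda^{-1}\|c_i^\ve-n_i\|_{L^\infty_T(L^2)}\\
&+\|\rho^\ve-q\,\delta_{\bar\Gamma(t)}\|_{L^\infty_T(H^{-1})}\le C\ve^{1/2}.
\end{split}\label{rate2}
\end{gather}
\end{thm}

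\begin{rmk}
\begin{enumerate}
\item For fixed $\lambda>0$, condition \eqref{par} allows any solubilities, hence any Galvani potential. If $k_i=n_i$, it allows every $\lambda\le\Lambda$, including thermal voltages ($\lambda=\ve$) and the range $\ve\ll\lambda\ll1$. The solubilities and recombination rates do not enter the limit.
\item We do not treat a fixed nonzero Galvani potential with $\lambda\to0$, where \cite{MY} predicts an additional drift of the drop. We also do not treat inertia, ion adsorption, vanishing electric Reynolds number, or singular solutions of \eqref{TM} such as those found in \cite{PBYS}.
\end{enumerate}
\end{rmk}

Uniform approximation of the field requires the Debye layer. Its profiles $R_i$ and $P$ are obtained in Proposition \ref{layer} from a one-dimensional Nernst-Planck-Poisson system. Write $\lay U=\eta(s)U(t,y',s/\ve)$, and let $a(t,y')$ be the area stretch of $\bar X$ on $\Gamma$.

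\begin{thm}\label{thm2}
In the setting of Theorem \ref{thm1}, put
$$e^\ve=(\na\Phi^\ve)\circ X^\ve-(\na\bar\Phi)\circ\bar X-\lay{P\n/(\kappa a)},$$
where $\n$ is the normal of $\bar\Gamma(t)$ at $\bar X(t,y')$. Then
$$\|e^\ve\|_{L^\infty_T(L^2)}+\ve^{1/2}\|e^\ve\|_{L^\infty_T(L^\infty)}+\bigl\|\lambda^{-1}(c_i^\ve\circ X^\ve-n_i)-k_i\lay{R_i}\bigr\|_{L^\infty_T(L^2)}\le C\ve.$$
If $q(t,\cdot)\not\equiv0$, there is $c>0$ such that $\|(\na\Phi^\ve-\na\bar\Phi)(t)\|_{L^2}\ge c\,\ve^{1/2}$ for small $\ve$.
\end{thm}

\begin{rmk}
Inside the layer, the field and the velocity gradient differ from their limits by order one, and the ions need not be near equilibrium. The proof rests on three facts. An $L^1$ estimate bounds the nonlinear layer for large data. The shear in the layer is tangential, so it does not act back on the ions at leading order. Finally, the time-integrated charge balance removes the factor $\ve^{-1}$ from Poisson's equation.

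Cut-off layer expansions, and the combination of Poisson's equation with the charge balance, are used in fixed domains in \cite{WXM,ZZ}. We also use conormal Sobolev spaces as in \cite{Gu,MR}, and a variant of Solonnikov's Lagrangian treatment of surface tension \cite{So}.
\end{rmk}

The paper is arranged as follows.

In Section \ref{s2}, we pass to Lagrangian coordinates and introduce the function spaces.

In Section \ref{s3}, we prove linear estimates which are uniform in $\ve$.

In Section \ref{s4}, we construct the layer and the approximate solution.

In Section \ref{s5}, we prove Theorems \ref{thm1} and \ref{thm2}. Appendix \ref{app} treats local existence for the limit system.

\section{Preliminaries and product estimates}\label{s2}

Throughout, $0<\ve\le1$, and constants in $\lesssim$ are independent of $\ve$, $\lambda$ and $k_i$. We write $f^\pm$ for the traces on $\Gamma$, and $[f]=f^+-f^-$. From now on $\na$ is taken in each phase separately, whereas $\dive$ is the distributional divergence in $\Omega$.

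\subsection{Lagrangian formulation}
Let $F=\na X$, $\dot F=\p_tF$, $K=\operatorname{cof}F$ and $A=K^TK$. If $\det F=1$, the Eulerian gradient is $K\na$. We keep the same letters for functions composed with the flow, and set
$$c_i=n_i+\lambda k_ir_i,\qquad\psi_i=(n_i/k_i-1)/\lambda.$$
By \eqref{par}, the constants $k_i$, $k_i^{-1}$ and $\psi_i$ are bounded. Define
\begin{align*}
\cS(F,\dot F,p,\na\Phi)&=\bigl(\mu(\dot FK^T+K\dot F^T)-p\Id+\kappa K\na\Phi\otimes K\na\Phi\bigr)K,\\
J_i&=D_iA(\ve k_i\na r_i+z_ic_i\na\Phi),\\
\cG_i(r)&=-\sum_j\alpha_{ij}(c_jk_ir_i+n_ik_jr_j).
\end{align*}
These expressions are polynomial, and $\sum_iz_i\cG_i=0$. The system \eqref{NPS} becomes
\begin{subequations}\label{L}
\begin{gather}
-\dive\cS=\gamma H(X)K\nu\,\delta_\Gamma,\qquad K:\dot F=0,\label{La}\\
k_i\p_tr_i=\ve\dive J_i+\cG_i(r),\qquad[r_i+\psi_i]=0,\label{Lb}\\
-\ve\dive(\kappa A\na\Phi)=\sum_iz_ik_ir_i.\label{Lc}
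\end{gather}
\end{subequations}
On $\Gamma$, both $K\nu$ and $H(X)$ depend only on $X|_\Gamma$.

To return to Eulerian variables we use a special case of Ball's theorem \cite[Theorem 2]{Ba}: \emph{a Lipschitz map of $\overline\Omega$ which is the identity on $\p\Omega$ and has $\det F\ge1/2$ a.e.\ is a homeomorphism of $\overline\Omega$, and its inverse is Lipschitz with gradient $F^{-1}\circ X^{-1}$.}

For the limit solution, put $N=\bar K\nu=a\n$ and $\bar Q^\pm=(\kappa\bar A\na\bar\Phi\cdot\nu)^\pm$ on $\Gamma$. This solution satisfies \eqref{La}, and \eqref{TM} becomes
\begin{equation}\label{TML}
\dive(\bar A\na\bar\Phi)=0\ \text{ in }\Omega_\pm,\qquad[\bar Q]=-aq,\qquad\bigl[\p_t\bar Q+\tfrac\sigma\kappa\bar Q\bigr]=0.
\end{equation}

\subsection{Function spaces}
Near $\p\Omega$ let $s$ be the distance to $\p\Omega$, and put $\nu=\na s$ in both collars. Choose smooth cut-offs $\zeta(s)$ and $\chi$ such that $\zeta=1$ for $|s|\le3h$, $\operatorname{supp}\zeta\subset\{|s|<4h\}$, $\chi=0$ for $|s|\le h$, and $\chi=1$ outside $\{|s|<2h\}$. With $\mathbf e_j$ the standard basis, set
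$$Z_j=\zeta\,\nu\times\mathbf e_j,\qquad Z_{3+j}=\tfrac12\operatorname{curl}(\chi\,\mathbf e_j\times y),\qquad j=1,2,3.$$
These fields are divergence free, and $Z_js=0$ for $|s|\le h$. Hence their flows preserve volume, $\Omega_\pm$ and $\Gamma$. Moreover
\begin{gather}
\zeta\na f=\zeta\nu\,\p_\nu f+\sum_{j\le3}(\nu\times\mathbf e_j)Z_jf,\qquad(1-\zeta)\p_jf=(1-\zeta)Z_{3+j}f,\label{span}\\
Z\na f=\na Zf-(\na Z)^T\na f,\qquad Z\dive G=\dive\bigl(ZG-(\na Z)G\bigr).\label{comm}
\end{gather}

Let $Z^\beta$ denote products of $|\beta|$ of these fields, and let $\|f\|_j=\sum_{|\beta|\le j}\|Z^\beta f\|_{L^2(\Omega)}$. We use the norms
\begin{gather*}
\|f\|_\cM=\ve^{-1/2}\|f\|_3,\qquad\|f\|_\cB=\|f\|_\cM+\|\ve\na f\|_\cM,\\
\|f\|_{\rm co}=\ve^{-1/2}(\|f\|_3+\ve\|f\|_4),\qquad|f|_j=\ve^{-1/2}\bigl(\|f\|_{H^j(\Gamma)}+\ve\|f\|_{H^{j+1}(\Gamma)}\bigr),\\
\|f\|_\cA=\sum_{|\beta|\le4}\|Z^\beta f\|_{L^\infty}+\|\ve\na f\|_\cM,\qquad\|f\|_\cD=\|\ve f\|_\cM+\ve^{-1/2}\sum_{|\beta|\le3}\|Z^\beta f\|_{H^{-1}}.
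\end{gather*}
A layer of height one and width $\ve$ has size one in $\cM$, $\cB$ and $\cA$. Clearly $\|f\|_{\rm co}\lesssim\|f\|_\cB$. By \eqref{comm},
\begin{equation}\label{divD}
\|\dive G\|_\cD\lesssim\|G\|_\cM+\|\ve\dive G\|_\cM.
\end{equation}
For $j>1$, the tame product estimate shows that $\ve^{1/2}|\cdot|_j$ is an algebra norm, uniformly in $\ve$.

As sets, these spaces do not depend on $\ve$. The class in Theorem \ref{thm1} is
\begin{equation}\label{class}
\begin{gathered}
\dot F,\,p\in L^2_T(\cB),\qquad H(X)\in L^2_T(H^{7/2}(\Gamma)),\\
\na\Phi\in C([0,T];\cB),\qquad r_i\in C([0,T];\cM)\cap L^2_T(\cB).
\end{gathered}
\end{equation}

\begin{lem}\label{prod}
\begin{enumerate}
\item One has
$$\|f\|_{L^\infty}\lesssim\|f\|_\cB,\qquad\|fg\|_\cM\lesssim\|f\|_\cB\|g\|_\cM,\qquad\|fg\|_\cB\lesssim\|f\|_\cB\|g\|_\cB.$$
Bounded families in $\cA$ are bounded multipliers of $\cM$ and $\cB$, and smooth functions of them are bounded in $\cA$.
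\item If $v\in H^1_0(\Omega)$, then $|v|_{7/2}+\ve^{-1/2}\|v\|_{L^\infty}\lesssim\|\na v\|_\cB$.
\item One has $\|Z_jf\|_\cB\lesssim\|\na f\|_{\rm co}$, $\|(1-\zeta)f\|_\cB\lesssim\|f\|_{\rm co}$ and
$$\|\zeta G\cdot\nu\|_\cB\lesssim\|G\|_{\rm co}+\|\ve\dive G\|_\cM.$$
\end{enumerate}
\end{lem}

\begin{proof}
Outside $\{|s|\le2h\}$, the norm $\|\cdot\|_3$ is equivalent to the $H^3$ norm, and $H^3$ is an algebra contained in $L^\infty$. In $\{|s|<3h\}$, the fields $Z_1,Z_2,Z_3$ span the tangent planes of the level sets of $s$. The one-dimensional Sobolev inequality, applied on each side of $S=\Gamma\cup\p\Omega$, therefore gives for $|\beta|\le3$
\begin{equation}\label{agmon}
\sup_{0<|s|<3h}\|Z^\beta f(\cdot,s)\|^2_{H^{3-|\beta|}(S)}\lesssim\|f\|_3\bigl(\|f\|_3+\|\na f\|_3\bigr)\lesssim\|f\|_\cB^2.
\end{equation}
On a compact surface, $H^3\subset L^\infty$, and $H^{3-j}\cdot H^{3-l}\subset L^2$ for $j+l\le3$. Together with Leibniz's rule, this proves the first two inequalities in (1). The rest of (1) follows from them by the product and chain rules.

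For (2), note that $Z^\beta v\in H^1_0$ for $|\beta|\le4$. Apply the trace theorem to these functions. Then use $\|v\|_3\lesssim\|\na v\|_3$ in the first inequality of \eqref{agmon}.

Part (3) follows from \eqref{span}, \eqref{comm} and the identity
$$\zeta\p_\nu(G\cdot\nu)=\zeta\dive G-\sum_{j\le3}(\nu\times\mathbf e_j)\cdot Z_jG.\qedhere$$
\end{proof}

\section{The uniform linear estimates}\label{s3}

We call a family of Lipschitz maps $X^a(t)$, $0\le t\le T$, \emph{admissible} if
\begin{itemize}
\item $X^a$ is the identity on $\p\Omega$ and $\det F^a\ge1/2$;
\item $F^a$ is bounded in $C([0,T];\cA)$;
\item $X^a|_{[0,T]\times\Gamma}$ is a fixed smooth family of embeddings.
\end{itemize}
By Ball's theorem such maps are uniformly bi-Lipschitz. Put $\Gamma_t=X^a(t,\Gamma)$ and $L_t=1-\Delta_{\Gamma_t}$, pulled back to $\Gamma$. On $\Gamma$ put $N=K^a\nu$ and $\n=N/|N|$.

In each lemma below we first prove a basic energy estimate and then \emph{differentiate} it, in the following sense. Composition with the time-$\theta$ flow of $Z=Z_j$ preserves the form of the problem. It changes the coefficients by $O(\theta)$, in $L^\infty(\Omega)$ and in $C^\infty(\Gamma)$. Applying the basic estimate to difference quotients shows that the $Z$-derivative of the solution lies in the energy space. By \eqref{comm}, this derivative solves the same problem. Its data are the $Z$-derivatives of the original data, plus terms linear in the data and in the quantities already estimated. The coefficients of these terms contain at most one $Z$-derivative of $F^a$. By induction, the basic estimate holds with up to four conormal derivatives on both sides.

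\begin{lem}\label{poisson}
For fixed $t$, the solution $\phi\in H^1_0$ of $-\dive(\kappa A^a\na\phi+G)=g$ satisfies
$$\|\na\phi\|_\cB\lesssim\|G\|_\cB+\|g\|_\cD.$$
The same holds with $\Id$ in place of $\kappa A^a$. In particular, every $g\in\cD$ equals $\dive G'$, where $G'$ depends linearly on $g$ and $\|G'\|_\cB\lesssim\|g\|_\cD$.
\end{lem}

\begin{proof}
Differentiating the Lax-Milgram estimate gives
$$\|\na\phi\|_j\lesssim\|G\|_j+\sum_{|\beta|\le j}\|Z^\beta g\|_{H^{-1}},\qquad j\le4.$$
Since $\|Zf\|_{H^{-1}}\lesssim\|f\|_{L^2}$, this bounds $\|\na\phi\|_{\rm co}$ as required. Lemma \ref{prod}(3) then bounds $Z_j\phi$ and $\zeta\kappa A^a\na\phi\cdot\nu$ in $\cB$. By \eqref{span}, the same bound holds for $|K^a\nu|^2\zeta\p_\nu\phi$. We divide by $|K^a\nu|^2\gtrsim1$, using Lemma \ref{prod}(1), and conclude by \eqref{span}.
\end{proof}

\begin{lem}\label{heat}
Let $G,g\in L^2_T(\cM)$. The solution $\varrho\in L^2_T(H^1_0)$ of
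\begin{equation}\label{linheat}
k_i\p_t\varrho=\ve\dive(\ve k_iD_iA^a\na\varrho+G)+g,\qquad\varrho(0)=0,
\end{equation}
belongs to $C([0,T];\cM)$. For $t\le T$,
$$\|\varrho\|_{L^\infty_t(\cM)}+\|\varrho\|_{L^2_t(\cB)}\lesssim\|(G,g)\|_{L^2_t(\cM)}.$$
\end{lem}

\begin{proof}
Lions' theorem gives a unique solution in $C([0,T];L^2)\cap L^2_T(H^1_0)$. Testing with $\varrho$ yields
$$\|\varrho\|_{L^\infty_t(L^2)}+\|\ve\na\varrho\|_{L^2_t(L^2)}\lesssim\|(G,g)\|_{L^2_t(L^2)}.$$
We differentiate this three times. The terms added to $ZG$ are linear in $G$ and $\ve\na\varrho$, so no power of $\ve$ is lost.
\end{proof}

\begin{lem}\label{stokes}
Let $\int_\Omega g=0$. If the right side of \eqref{stest} is finite, the problem
\begin{equation}\label{linst}
\left\{\begin{aligned}
&-\dive\bigl(\cS(F^a,\na v,\pi,0)+G\bigr)=\bigl(-\gamma(L_tf)N+\tau\bigr)\delta_\Gamma,\qquad K^a:\na v=g,\\
&\p_tf=\n\cdot v+\ell\ \text{ on }\Gamma,\qquad f(0)=0,\qquad v\in H^1_0,\qquad\textstyle\int_\Omega\pi=0
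\end{aligned}\right.
\end{equation}
has a unique solution, and for $t\le T$
\begin{equation}\label{stest}
\int_0^t\bigl(\|(\na v,\pi)\|_\cB^2+|f|_{9/2}^2\bigr)\,dt'\lesssim\int_0^t\bigl(\|(G,g)\|_\cB^2+|\tau|_{5/2}^2+|\ell|_{7/2}^2\bigr)\,dt'.
\end{equation}
\end{lem}

\begin{proof}
{\bf Step 1.} The stationary problem.

Fix $t$ and replace $-\gamma L_tf$ by a given $\varpi\in H^{-1/2}(\Gamma)$. In the variable $x=X^a(t,y)$, the first line of \eqref{linst} is a Stokes system in $\Omega$ with viscosity $\mu\det F^a$. This viscosity is bounded above and below. Korn's inequality and the bounded right inverse of the divergence \cite[Chapter III]{Ga} give a unique solution, with
\begin{equation}\label{stat}
\|(\na v,\pi)\|_{L^2}\lesssim\|(G,g)\|_{L^2}+\|(\varpi,\tau)\|_{H^{-1/2}(\Gamma)}.
\end{equation}

When $G$, $g$ and $\tau$ vanish, put $\cT_t\varpi=\n\cdot v\in H^{1/2}(\Gamma)$. Let $(\cdot,\cdot)_t$ be the pairing of $L^2(\Gamma_t)$. Testing with $v$ gives $(\cT_t\varpi,\varpi)_t\gtrsim\|\na v\|_{L^2}^2$.

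Now let $\varphi\in H^{1/2}(\Gamma_t)$ have mean zero on each component of $\Gamma_t$. Then $\varphi\n$ has zero flux out of each component of $\Omega\setminus\Gamma_t$. It therefore extends to a divergence free $w\in H^1_0(\Omega)$ with $\|w\|_{H^1}\lesssim\|\varphi\|_{H^{1/2}}$. Testing with $w$ bounds $\varpi$ in $H^{-1/2}$, modulo its means on the components, by $\|\na v\|_{L^2}$. Since $L_tf$ and $f$ have the same means,
\begin{equation}\label{garding}
\|f\|_{H^{3/2}}^2\lesssim(\cT_tL_tf,L_tf)_t+\|f\|_{L^2}^2.
\end{equation}

\noindent{\bf Step 2.} The evolution problem.

By Step 1, \eqref{linst} is equivalent to $\p_tf+\gamma\cT_tL_tf=\ell'$, $f(0)=0$, where
$$\|\ell'\|_{H^{1/2}}\lesssim\|(G,g)\|_{L^2}+\|\tau\|_{H^{-1/2}}+\|\ell\|_{H^{1/2}}.$$
For $f\in L^2_T(H^{3/2})\cap H^1_T(H^{1/2})$, we pair the equation with $L_tf$ and use \eqref{garding}:
$$\frac d{dt}(L_tf,f)_t+c\|f\|_{H^{3/2}}^2\lesssim\|f\|_{H^1}^2+\|\ell'\|_{H^{1/2}}^2.$$
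This gives uniqueness and an a priori bound.

For existence, add $\epsilon L_tf$ to the left side. The resulting equation is a heat equation with a lower order perturbation, and is solvable in $L^2_T(H^2)\cap H^1_T(L^2)$. The bound is uniform in $\epsilon$, and we pass to the weak limit. With \eqref{stat}, we obtain the case $j=0$ of
\begin{multline*}
\int_0^t\bigl(\|(\na v,\pi)\|_j^2+\|f\|_{H^{j+3/2}}^2\bigr)\,dt'\\
\lesssim\int_0^t\bigl(\|(G,g)\|_j^2+\|\tau\|_{H^{j-1/2}}^2+\|\ell\|_{H^{j+1/2}}^2\bigr)\,dt'.
\end{multline*}

On differentiating, the terms added to $(ZG,Zg)$ are linear in $(G,\na v,\pi)$. Those added to $Z\tau$ are linear in $\tau$ and in derivatives of $f$ of order at most two. The term added to $Z\ell$ is $Z\n\cdot v$. The new divergence datum equals $K^a:\na Zv$, which has mean zero by Piola's identity. Hence the estimate holds for $j\le4$. The cases $j=3,4$ give \eqref{stest} with $\|(\na v,\pi)\|_{\rm co}$ on the left.

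\noindent{\bf Step 3.} The normal derivative.

The matrix $\cS(F^a,\na v,\pi,0)+G$ is divergence free in each phase. Apply Lemma \ref{prod}(3) in each phase, together with \eqref{span} and the constraint $K^a:\na v=g$. With $v_\nu=\zeta\p_\nu v$ and $N^a=K^a\nu$, we obtain the desired $\cB$ bound for
$$\mu\bigl(|N^a|^2v_\nu+(v_\nu\cdot N^a)N^a\bigr)-\zeta\pi N^a\qquad\text{and}\qquad v_\nu\cdot N^a.$$
The scalar product of the first quantity with $N^a$ now bounds $\zeta\pi$, and then $v_\nu$ is bounded too. The remaining parts $Z_jv$ and $(1-\zeta)\pi$ are covered by Lemma \ref{prod}(3).
\end{proof}

\section{Analysis of the Debye layer}\label{s4}

A profile is a function of $(t,y',\xi)\in[0,T]\times\Gamma\times\R$. In formulas for profiles, material constants and traces of the limit solution take their $\pm$ values for $\pm\xi>0$. Let $H^1_\omega$ consist of the functions in $L^2_\omega$ whose derivative on each half-line is in $L^2_\omega$. As in Section \ref{s2}, the $\xi$-derivative of a flux is distributional on $\R$. Other $\xi$-derivatives are taken on each half-line.

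\medskip
\noindent$\bullet$ {\bf The ionic layer.}
For each $y'\in\Gamma$ we consider
\begin{equation}\label{1D}
\left\{\begin{aligned}
&k_i\p_tR_i=\p_\xi\Theta_i+\cG_i(R),\qquad[R_i+\psi_i]=0,\qquad R_i|_{t=0}=b_i/k_i,\\
&\Theta_i=D_i\bigl(a^2k_i\p_\xi R_i+z_iC_iQ/\kappa\bigr),\qquad C_i=n_i+\lambda k_iR_i,\\
&Q=\bar Q^--\int_{-\infty}^\xi\sum_jz_jk_jR_j\,d\xi'.
\end{aligned}\right.
\end{equation}

\begin{prop}\label{layer}
The system \eqref{1D} has a unique solution
$$R\in C^\infty\bigl(\Gamma;C([0,T];L^2_\omega)\cap L^2_T(H^1_\omega)\bigr).$$
Moreover $P:=Q-\bar Q^\pm$ belongs to $C^\infty(\Gamma;C([0,T];H^1_\omega))$. The bounds are uniform under \eqref{par}.
\end{prop}

\begin{proof}
{\bf Step 1.} Local solution and positivity.

Choose $R_i^\sharp(\xi)$, piecewise smooth and supported in $[-1,1]$, with $[R_i^\sharp+\psi_i]=0$. Then $U=R-R^\sharp$ has no jump and solves
\begin{equation}\label{U}
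k_i\p_tU_i=\p_\xi\bigl(D_ik_i(a^2\p_\xi U_i+\lambda z_iU_iQ/\kappa)\bigr)+\p_\xi B_i+\cG_i(R),
\end{equation}
where $B_i=D_i(a^2k_i\p_\xi R_i^\sharp+z_i(n_i+\lambda k_iR_i^\sharp)Q/\kappa)$. We have
\begin{equation}\label{Q}
\|Q\|_{L^\infty}+\|\p_\xi Q\|_{L^1}\lesssim1+\|U\|_{L^1}\lesssim1+\|U\|_{L^2_\omega}.
\end{equation}
So $\p_\xi B_i$ is a measure of total mass $\lesssim1+\|U\|_{L^1}$. It is the sum of a Dirac mass at $0$ and a function whose $L^2_\omega$ norm is $\lesssim1+\|U\|_{L^2_\omega}$. Also
$$\|U_iU_j\|_{L^2_\omega}\lesssim\|U\|_{L^2_\omega}^{3/2}\|U\|_{H^1_\omega}^{1/2}.$$
Lions' theorem and a contraction argument give a unique local solution. It continues as long as $\|U\|_{L^2_\omega}$ stays bounded.

The function $w=C_i/k_i$ has no jump and solves
$$k_i\p_tw=\p_\xi\bigl(D_ik_i(a^2\p_\xi w+\lambda z_iwQ/\kappa)\bigr)-k_iw\sum_j\alpha_{ij}C_j+\sum_j\alpha_{ij}n_in_j.$$
The drift is bounded, $C_j\in L^2_t(L^\infty)$, and the source is nonnegative. Testing with $\min(w,0)$ gives $C_i\ge0$.

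\noindent{\bf Step 2.} Global bounds.

Test \eqref{U} with $\varphi_\epsilon(U_i)$, where $\varphi_\epsilon(x)=x(x^2+\epsilon^2)^{-1/2}$. The diffusion term has a good sign. The drift term tends to zero as $\epsilon\to0$ by dominated convergence. Indeed, $x\varphi_\epsilon'(x)$ is bounded and tends to zero pointwise, and $\p_\xi U_i\in L^1$. Since $C_j\ge0$,
$$\varphi_\epsilon(U_i)\cG_i(R)\le C\sum_j\bigl(C_j|R_i^\sharp|+|R_j|\bigr).$$
It follows that
$$\|U(t)\|_{L^1}\lesssim1+\int_0^t\|U\|_{L^1}\,dt'.$$
By Gronwall's inequality and \eqref{Q}, $|Q|\lesssim1$.

Next test \eqref{U} with $e^{2\omega|\xi|}U_i$. We drop the nonpositive terms $-\alpha_{ij}C_jk_iU_i^2$ and use the trace inequality at $\xi=0$. This gives
$$\frac d{dt}\sum_i\|k_i^{1/2}U_i\|_{L^2_\omega}^2+c\|\p_\xi U\|_{L^2_\omega}^2\lesssim1+\|U\|_{L^2_\omega}^2.$$
Hence the solution exists on $[0,T]$, with uniform bounds.

\noindent{\bf Step 3.} Dependence on $y'$.

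Equation \eqref{U} is quadratic in $U$, and its data are smooth in $y'$. Its linearization in a direction $U'$ has the same principal part. The remaining terms are a flux in $L^2_\omega$, a source in $L^2_\omega$ and a Dirac mass at $0$. Each is bounded by $C(1+\|U\|_{H^1_\omega})\|U'\|_{L^2_\omega}$. Since $U\in L^2_T(H^1_\omega)$, the energy estimate and Gronwall's inequality show that the linearized problem has a uniformly bounded inverse. The implicit function theorem gives smoothness in $y'$, with uniform bounds.

\noindent{\bf Step 4.} Matching.

Let $Q_\infty$ be the limit of $Q$ as $\xi\to+\infty$. Multiply the first equation of \eqref{1D} by $z_i$, sum over $i$ and integrate over $\R$. We find
$$\p_tQ_\infty+\frac{\sigma^+}{\kappa^+}Q_\infty=\p_t\bar Q^-+\frac{\sigma^-}{\kappa^-}\bar Q^-,\qquad Q_\infty(0)=\bar Q^-(0)-q_0.$$
By \eqref{TML}, $\bar Q^+$ solves the same problem, so $Q_\infty=\bar Q^+$. Therefore $P=\int_\xi^{\pm\infty}\sum_jz_jk_jR_j\,d\xi'$ for $\pm\xi>0$. Young's inequality gives $\|P\|_{H^1_\omega}\lesssim\|R\|_{L^2_\omega}$, and likewise for $y'$-derivatives.
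\end{proof}

\noindent$\bullet$ {\bf The velocity, potential and pressure layers.}
Let $E$ be the part of $(\bar K\na\bar\Phi)^\pm$ orthogonal to $N$. It has no jump, and
$$(\bar K\na\bar\Phi)^\pm=E+\frac{\bar Q^\pm N}{\kappa a^2}.$$
Let $M=(\p_t\bar F\,\bar K^T)^\pm$ be the trace of the limit velocity gradient. We define
\begin{gather*}
\p_tV=MV-\frac{PE}{\mu a^2},\qquad V|_{t=0}=0,\qquad\Xi=\int_0^\xi V\,d\xi',\\
\Psi=\int_0^\xi\Bigl(\frac P{\kappa a^2}+V\cdot E\Bigr)d\xi',\qquad\Pi=\frac{Q^2-(\bar Q^\pm)^2}{\kappa a^2}.
\end{gather*}
The profiles $V$, $\p_tV$, $\p_\xi\Psi$ and $\Pi$ have the regularity of $P$. In particular $\Xi$, $\p_t\Xi$, $\Psi$ and their $y'$-derivatives are bounded.

We mark with $\flat$ the quantities computed from
$$F^\flat=\bar F^\pm+V\otimes\nu,\qquad(\na\Phi)^\flat=(\na\bar\Phi)^\pm+\p_\xi\Psi\,\nu,\qquad p^\flat=\bar p^\pm+\Pi,$$
together with $r^\flat=R$ and $(\ve\na r)^\flat=\p_\xi R\,\nu$.

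\begin{lem}\label{alg}
One has
$$\det F^\flat=1,\qquad\kappa A^\flat(\na\Phi)^\flat\cdot\nu=Q,\qquad J_i^\flat\cdot\nu=\Theta_i,\qquad\cS^\flat\nu=\bar\cS^\pm\nu.$$
\end{lem}

\begin{proof}
Since $\p_tN=-M^TN$ and $E\cdot N=0$, we have $V\cdot N=0$. Also $F^\flat=(\Id+V\otimes N)\bar F^\pm$. Thus $\det F^\flat=1$ and $K^\flat=(\Id-N\otimes V)\bar K^\pm$. It follows that
\begin{equation}\label{field}
K^\flat\nu=N,\qquad K^\flat(\na\Phi)^\flat=E+\frac{QN}{\kappa a^2}.
\end{equation}
This proves the second and third identities.

The equation for $V$ says that $\dot F^\flat(K^\flat)^T=M-\frac P{\mu a^2}E\otimes N$. Adding the viscous, pressure and Maxwell contributions, we get
$$(\cS^\flat-\bar\cS^\pm)\nu=-PE-\Pi N+\Bigl(PE+\frac{Q^2-(\bar Q^\pm)^2}{\kappa a^2}N\Bigr)=0.\qedhere$$
\end{proof}

\noindent$\bullet$ {\bf The approximate solution.}
We set
$$X^a=\bar X+\ve\lay\Xi,\qquad\Phi^a=\bar\Phi+\ve\lay\Psi,\qquad p^a=\bar p+\lay\Pi,\qquad r^a=\lay R.$$
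These functions satisfy the initial and boundary conditions, and $X^a$, $\Phi^a$ and $r^a_i+\psi_i$ have no jump. Moreover $X^a=\bar X$ on $\Gamma$.

In the next lemma time is fixed. The constants are proportional to the norm of the profile in a Sobolev space over $\Gamma$ with values in $L^2_\omega$ or $H^1_\omega$.

\begin{lem}\label{prof}
Let $g$ be piecewise smooth and supported in the collar $\{|s|<h\}$ of $\Gamma$. Write $U_\ve=U(y',s/\ve)$.
\begin{enumerate}
\item If $U\in C^\infty(\Gamma;L^2_\omega)$, then $\|gU_\ve\|_\cM\lesssim1$ and $\|gU_\ve\|_\cD\lesssim\ve^{1/2}$. If $U\in C^\infty(\Gamma;H^1_\omega)$, then $\|gU_\ve\|_\cB+\|gU_\ve\|_\cA\lesssim1$. All these bounds gain a factor $\ve$ when $g^\pm=0$.
\item If $G\in C^\infty(\Gamma;L^2_\omega)$ is vector valued, then
$$\dive\lay G=\ve^{-1}\lay{\p_\xi(G\cdot\nu)}+\dive G',\qquad\|G'\|_\cB\lesssim\ve^{1/2}.$$
Here $\ve^{-1}\lay{\delta_0}=\delta_\Gamma$.
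\end{enumerate}
\end{lem}

\begin{proof}
On the support of $g$, the fields $Z_j$ do not differentiate in $s$. The bounds in $\cM$, $\cB$ and $\cA$ thus follow from the substitution $s=\ve\xi$. For $w\in H^1_0$,
$$\Bigl|\int_\Omega wZ^\beta(gU_\ve)\,dy\Bigr|\lesssim\ve\sum_{j\le|\beta|}\|\na_{y'}^jU\|_{L^2_{y'}L^1_\xi}\|w\|_{L^2_{y'}L^\infty_s}\lesssim\ve\|w\|_{H^1}.$$
This gives the bound in $\cD$. If $g^\pm=0$, write $g=s\wt g$. Then $gU_\ve=\ve\wt g\,(\xi U)_\ve$, and we apply these bounds with $\omega/2$.

In (2), the difference $\dive\lay G-\ve^{-1}\lay{\p_\xi(G\cdot\nu)}$ is a sum of terms $gU_\ve$, where $U$ is a component of $G$ or $\na_{y'}G$. We conclude by (1) and Lemma \ref{poisson}.
\end{proof}

\begin{prop}\label{res}
For small $\ve$, $X^a$ is admissible. The functions $F^a$, $\dot F^a$, $p^a$ and $\na\Phi^a$ are bounded in $C([0,T];\cA)$, and $r^a$ is bounded in $C([0,T];\cM)\cap L^2_T(\cB)$. Furthermore
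\begin{gather*}
-\dive(\cS^a-\cE)=\gamma\bar HN\delta_\Gamma,\qquad-\ve\dive(\kappa A^a\na\Phi^a-\cE_0)=\sum_iz_ik_ir_i^a,\\
k_i\p_tr_i^a=\ve\dive(J_i^a-\cE_i)+\lay{\cG_i(R)},
\end{gather*}
where
$$\|(\cE,\cE_0,K^a:\dot F^a)\|_{C([0,T];\cB)}+\|(\cE_i,\cG_i(r^a)-\lay{\cG_i(R)})\|_{L^2_T(\cM)}\lesssim\ve^{1/2}.$$
\end{prop}

\begin{proof}
Write $f\approx g$ if $\|f-g\|_{C([0,T];\cB)}\lesssim\ve^{1/2}$. Direct differentiation gives
$$F^a\approx\bar F+\lay{V\otimes\nu},\quad\dot F^a\approx\p_t\bar F+\lay{\p_tV\otimes\nu},\quad\na\Phi^a\approx\na\bar\Phi+\lay{\p_\xi\Psi\,\nu}.$$
Indeed, the differences are $\ve$ times smooth multiples of $\Xi$, $\p_t\Xi$, $\Psi$ and their $y'$-derivatives. These differences are also bounded in $\cA$. Similarly, $\ve\na r^a-\lay{\p_\xi R\,\nu}$ is $O(\ve)$ in $L^\infty_T(\cM)$. The stated bounds on the approximate solution now follow from Lemma \ref{prof}(1).

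Let $\mathcal P$ be a polynomial, let $\bar w$ be piecewise smooth, and let $U$ have the regularity of $P$. Then
\begin{equation}\label{taylor}
\mathcal P(\bar w+\lay U)\approx\mathcal P(\bar w)+\lay{\mathcal P(\bar w^\pm+U)-\mathcal P(\bar w^\pm)}.
\end{equation}
This holds because, by Taylor's formula, the difference is a sum of terms $g\,(U^j)_\ve$ with $j\ge1$ and $g^\pm=0$. The same argument applies to $J_i$ and $\cG_i$, with errors measured in $L^2_T(\cM)$. There we use that $J_i$ is affine in $(r,\ve\na r)$ and that $R_iR_j\in L^2_T(L^2_\omega)$.

By \eqref{taylor} and Lemmas \ref{prod} and \ref{alg}, we have $\det F^a\approx1$ and $K^a:\dot F^a\approx0$. In particular $X^a$ is admissible.

Next, $\cS^a\approx\bar\cS+\lay{\cS^\flat-\bar\cS^\pm}$. The last profile annihilates $\nu$, so Lemma \ref{prof}(2) gives the momentum equation.

Finally, let $\bar G$ be either $\kappa\bar A\na\bar\Phi$ or $z_iD_in_i\bar A\na\bar\Phi$. By \eqref{TML}, $\dive\bar G=[\bar G\cdot\nu]\delta_\Gamma$. Lemma \ref{prof}(2) therefore gives
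$$\dive\bigl(\bar G+\lay{G^\flat-\bar G^\pm}\bigr)=\ve^{-1}\lay{\p_\xi(G^\flat\cdot\nu)}+\dive G'.$$
By Lemma \ref{alg}, $G^\flat\cdot\nu$ equals $Q$ in the first case and $\Theta_i$ in the second. The two remaining equations follow from \eqref{1D}.
\end{proof}

\section{The convergence to the leaky dielectric model}\label{s5}

\subsection{The equations for the remainder}
We seek a solution of \eqref{L} in the form
$$X=X^a+Y,\quad Y=\int_0^tv\,dt',\quad p=p^a+\pi,\quad r=r^a+\varrho,\quad\Phi=\Phi^a+\phi,$$
with $v,\varrho,\phi\in H^1_0$ and $\int_\Omega\pi=0$.

Let $\mathrm{II}$ be the second fundamental form of $\Gamma_t=\bar\Gamma(t)$. The first variation of the mean curvature is
$$-L_t(\n\cdot Y)+\mathbf b\cdot Y,\qquad\mathbf b=(1+|\mathrm{II}|^2)\n+\na_{\Gamma_t}\bar H.$$
We define $\cR$ by
\begin{equation}\label{curv}
H(\bar X+Y)=\bar H-L_t\bigl(\n\cdot Y+\cR(t,Y)\bigr)+\mathbf b\cdot Y.
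\end{equation}
The curvature is a polynomial in the first and second tangential derivatives of $X$, divided by $|K\nu|^3$. The norm $\ve^{1/2}|\cdot|_{3/2}$ is an algebra norm, and $L_t^{-1}$ gains two derivatives. Hence $\cR$ is smooth in $(t,Y)$ on a fixed ball, when both $Y$ and $\cR$ are measured by $\ve^{1/2}|\cdot|_{7/2}$. Its derivatives are bounded uniformly in $\ve$, and it vanishes to second order at $Y=0$.

We treat $f=\n\cdot Y+\cR(t,Y)$ as a separate unknown. This avoids a loss of derivatives in the tangential part of $Y$. By Proposition \ref{res}, \eqref{La} is the system \eqref{linst} with
\begin{equation}\label{d1}
\begin{aligned}
G&=\cS(F,\dot F,p,\na\Phi)-\cS^a-\cS(F^a,\na v,\pi,0)+\cE,\\
g&=K^a:\na v-K:\dot F,\\
\tau&=\gamma(\mathbf b\cdot Y)N+\gamma(\bar H-L_tf+\mathbf b\cdot Y)(K\nu-N),\\
\ell&=\p_t\n\cdot Y+(\p_t\cR)(t,Y)+D_Y\cR(t,Y)v.
\end{aligned}
\end{equation}
Piola's identity gives $\int_\Omega g=0$. Equation \eqref{Lb} is \eqref{linheat} for $\varrho_i$, with data
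\begin{equation}\label{d2}
G_i=J_i-J_i^a-\ve k_iD_iA^a\na\varrho_i+\cE_i,\qquad g_i=\cG_i(r)-\lay{\cG_i(R)}.
\end{equation}
Note that $\sum_iz_ig_i=0$. Finally, \eqref{Lc} reads
\begin{equation}\label{d3}
-\dive(\kappa A^a\na\phi+G_0)=\ve^{-1}\sum_iz_ik_i\varrho_i,\qquad G_0=\kappa(A-A^a)\na\Phi+\cE_0.
\end{equation}

Consider tuples $\cU=(v,\pi,f,\varrho,\phi)$ with $\varrho\in C([0,T];\cM)$ and $\na\phi\in C([0,T];\cB)$. Put
$$\fN_t(\cU)^2=\sup_{[0,t]}\bigl(\|\varrho\|_\cM^2+\|\na\phi\|_\cB^2\bigr)+\int_0^t\bigl(\|(\na v,\pi,\varrho)\|_\cB^2+|f|_{9/2}^2\bigr)\,dt'.$$
We define $\cU'=\cF(\cU)$ in two stages.
\begin{enumerate}
\item Compute \eqref{d1} and \eqref{d2} from $\cU$. Obtain $(v',\pi',f')$ from Lemma \ref{stokes} and $\varrho'$ from Lemma \ref{heat}.
\item Solve \eqref{d3} for $\phi'$, with $\varrho'$ on the right side. In $G_0$, compute $A$ from the new $Y'$ and $\Phi$ from the old $\phi$.
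\end{enumerate}

\subsection{Estimate of $\fN_t$}
Let $\vartheta(t)=1+\|r^a(t)\|_\cB$. This function is bounded in $L^2(0,T)$.

\begin{prop}\label{contr}
There exist $C_0,\delta_0>0$ such that the following holds for small $\ve$. First, $\fN_T(\cF(0))\le C_0\ve^{1/2}$. Second, if $\ve^{1/2}\le\delta\le\delta_0$ and $\fN_t(\cU_1),\fN_t(\cU_2)\le\delta$, then $\wt\cU=\cU_1-\cU_2$ satisfies
\begin{equation}\label{lip}
\fN_t\bigl(\cF(\cU_1)-\cF(\cU_2)\bigr)^2\le C_0\int_0^t\vartheta^2\fN_{t'}(\wt\cU)^2\,dt'+C_0\delta^2\fN_t(\wt\cU)^2.
\end{equation}
\end{prop}

\begin{proof}
Tildes denote differences. Let $I(t)$ be the right side of \eqref{lip} with $C_0=1$.

\noindent{\bf Step 1.} The Stokes and Nernst-Planck equations.

Put $d(\cU)=\|(\na v,\pi,\varrho)\|_\cB+|f|_{9/2}$. By Lemma \ref{prod}(2),
$$|Y(t)|_{7/2}\lesssim\|\na Y(t)\|_\cB\lesssim\fN_t(\cU),\qquad|v|_{7/2}\lesssim d(\cU).$$
We inspect the data in turn.
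\begin{itemize}
\item Apart from their values at $\cU=0$, $G$ and $g$ are polynomials in $\na Y$, $\na\phi$, $\na v$ and $\pi$, with coefficients bounded in $\cA$. They are affine in $(\na v,\pi)$. Every monomial containing $\na v$ or $\pi$ also contains $\na Y$.
\item The functions $\tau$ and $\ell$ are affine in $L_tf$ and in $v$ respectively. The corresponding coefficients vanish at $Y=0$.
\item Each monomial of $G_i-\cE_i$ contains at most one of $r^a$, $\ve\na r^a$, $\varrho$, $\ve\na\varrho$. We place that factor in $\cM$, and the others in $\cA$ or $\cB$. Every monomial containing $\ve\na\varrho$ also contains $\na Y$.
\item One has $\|\wt g_i\|_\cM\lesssim(\vartheta+d(\cU_1)+d(\cU_2))\|\wt\varrho\|_\cM$.
\end{itemize}
Lemma \ref{prod} and the properties of $\cR$ therefore give, for a.e.\ $t'\le t$,
\begin{multline*}
\|(\wt G,\wt g)\|_\cB+|\wt\tau|_{5/2}+|\wt\ell|_{7/2}+\|(\wt G_i,\wt g_i)\|_\cM\\
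\lesssim\bigl(\vartheta+d(\cU_1)+d(\cU_2)\bigr)\fN_{t'}(\wt\cU)+\delta\,d(\wt\cU).
\end{multline*}
The integral over $(0,t)$ of the square of the right side is $\lesssim I(t)$. Lemmas \ref{heat} and \ref{stokes} thus prove \eqref{lip} for the components $(v',\pi',f',\varrho')$.

At $\cU=0$ the data are $O(\ve^{1/2})$ by Proposition \ref{res}, and so are these components. Comparing $\cU_j$ with $0$, we also obtain $\|\na Y_j'\|_{L^\infty_t(\cB)}\lesssim\delta$.

\noindent{\bf Step 2.} The Poisson equation.

Multiply the equation for $\varrho_i'$ by $z_i$, sum over $i$ and integrate in time. Since $\sum_iz_ig_i=0$,
$$\ve^{-1}\sum_iz_ik_i\varrho_i'(t)=\dive\int_0^t\sum_iz_i\bigl(\ve k_iD_iA^a\na\varrho_i'+G_i\bigr)\,dt'.$$
By \eqref{divD} and Step 1, the difference of the right sides of \eqref{d3} has $\cD$ norm $\lesssim I(t)^{1/2}$. Moreover
$$\|\wt G_0\|_\cB\lesssim\|\na\wt Y'\|_\cB+\delta\|\na\wt\phi\|_\cB\lesssim I(t)^{1/2}.$$
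Lemma \ref{poisson} completes the proof of \eqref{lip}. At $\cU=0$, the same argument gives $\|\na\phi'\|_\cB\lesssim\ve^{1/2}$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $\delta\le\delta_0$ with $C_0\delta^2\le1/8$, and put
$$\|\cU\|_*=\sup_{t\le T}\ \exp\Bigl(-4C_0\int_0^t\vartheta^2\,dt'\Bigr)\fN_t(\cU).$$
This norm is uniformly equivalent to $\fN_T$. By \eqref{lip}, $\cF$ has Lipschitz constant $1/2$ for $\|\cdot\|_*$ on $\{\fN_T\le\delta\}$. For small $\ve$, this set contains the ball $\{\|\cU\|_*\le2C_0\ve^{1/2}\}$, and $\cF$ maps that ball into itself. Hence $\cF$ has a fixed point, with
\begin{equation}\label{final}
\fN_T(\cU)\lesssim\ve^{1/2}.
\end{equation}

Integrating the equation for $f$ gives $f=\n\cdot Y+\cR(t,Y)$. By \eqref{curv}, the fixed point solves \eqref{L} in the class \eqref{class}. Since $\det F=1$, Ball's theorem shows that $X$ is bi-Lipschitz. We thus obtain a solution of \eqref{NPS}. As in Proposition \ref{layer}, testing with $\min(c_i/k_i,0)$ gives $c_i\ge0$.

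Consider another solution in the class \eqref{class}. Normalize its pressure and put $f=L_t^{-1}(\bar H+\mathbf b\cdot Y-H(X))$. Its norm $\fN_t$ is continuous in $t$. At $t=0$ it agrees with our solution, because \eqref{Lc} determines $\Phi(0)$. Suppose the two agree on $[0,t_0]$. By \eqref{final}, both have norm at most $\delta$ on a slightly longer interval. There both are fixed points of $\cF$, so they agree by \eqref{lip}. This proves uniqueness.

By \eqref{final} and Lemma \ref{prod}(2),
$$\|(Y,\phi)\|_{L^\infty_T(L^\infty)}+\|Y\|_{L^\infty_T(H^{7/2}(\Gamma))}+\|v\|_{L^2_T(L^\infty)}\lesssim\ve.$$
The correctors $\ve\lay\Xi$, $\ve\lay{\p_t\Xi}$ and $\ve\lay\Psi$ are uniformly $O(\ve)$. Since $\bar u$ and $\bar\Phi$ are Lipschitz, \eqref{rate1} follows.

In Lagrangian variables, $r_i$ and the differences of $K\na\Phi$ and $\dot FK^T$ from their limits are bounded in $\cM$. The bound is in $L^\infty_T$ for the first two, and in $L^2_T$ for the third. They are therefore $O(\ve^{1/2})$ in $L^2(\Omega)$.

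To return to Eulerian variables, let $w$ be smooth up to $\bar\Gamma(t)$ from each side. Then $w\circ X^\ve-w\circ\bar X$ is bounded, and it is $O(\ve)$ outside a strip $\{|s|\le C\ve\}$ around $\Gamma$. Its $L^2$ norm is thus $O(\ve^{1/2})$. We apply this to $\na\bar\Phi$, $\kappa\na\bar\Phi$ and $\na\bar u$. Together with \eqref{NPSb} and \eqref{TM}, this proves \eqref{rate2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By \eqref{field}, \eqref{taylor} and \eqref{final},
$$\|e^\ve\|_{L^\infty_T(\cB)}+\|\varrho\|_{L^\infty_T(\cM)}\lesssim\ve^{1/2}.$$
With Lemma \ref{prod}(1), this gives the upper bounds.

Suppose that $q(t,\cdot)\not\equiv0$. Then $|[P]|=|aq|\ge c$ on an open subset of $\Gamma$. For $y'$ in this set, $|P|\ge c/2$ on one side of $\xi=0$. On each half-line, $P$ is uniformly H\"older continuous and decays uniformly. Hence there is an interval of length $c'$ in a fixed range $|\xi|\le C$ on which $Q/\kappa$ stays at distance at least $c'$ from both numbers $\bar Q^\pm/\kappa^\pm$.

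The corresponding points $y$ fill a set of measure $\gtrsim\ve$. On this set,
$$N\cdot(\na\Phi^\ve)\circ X^\ve=Q/\kappa+O(\ve^{1/2}),$$
whereas $N\cdot(\na\bar\Phi)\circ X^\ve$ is within $O(\ve)$ of one of the two numbers. Since $X^\ve$ preserves volume, the lower bound follows.
\end{proof}

\appendix
\section{The local solvability of the limit system}\label{app}

\begin{prop}\label{local}
For smooth $\Gamma$, $q_0$ and $W$, the leaky dielectric model has a smooth solution on some interval $[0,T]$.
\end{prop}

\begin{proof}
We use Section \ref{s3} with $\ve=1$, $T\le1$ and $X^a(t,y)=y$. Let $\Phi_0$ be the piecewise smooth solution of $-\dive(\kappa\na\Phi_0)=q_0\delta_\Gamma$ with boundary value $W(0)$. We solve \eqref{La} together with
\begin{equation}\label{amp}
\dive\Bigl(\kappa A\na\Phi+\int_0^t\sigma A\na\Phi\,dt'-\kappa\na\Phi_0\Bigr)=0.
\end{equation}
This implies \eqref{TML}. Indeed, in each phase $w=\dive(A\na\Phi)$ satisfies $\kappa w+\sigma\int_0^tw\,dt'=0$, so $w=0$. The jump conditions are the singular part of \eqref{amp}.

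Extend $W$ smoothly to $\Omega$ and write $X=y+Y$, $\Phi=W+\phi$ and $p=\pi$. Use \eqref{curv} with the fixed surface $\Gamma$, whose curvature is $H_0$, as reference. Then \eqref{La} is the system \eqref{linst} with
$$G=\cS(F,\na v,\pi,\na\Phi)-\cS(\Id,\na v,\pi,0),$$
with $g$ and $\ell$ as in \eqref{d1}, and with $\gamma H_0\nu$ added to $\tau$. Equation \eqref{amp} has the form $\dive(\kappa\na\phi+G_0)=0$. Lemmas \ref{poisson} and \ref{stokes} thus define a map $\cF_0$ on tuples $\cU=(v,\pi,f,\phi)$.

We have $\|\na Y\|_{L^\infty_T(\cB)}\le T^{1/2}\fN_T(\cU)$. Each term of the data that depends on $\cU$ contains a factor of $Y$ or its derivatives, or a time integral, or is bounded in time and measured in $L^2_T$. So $\cF_0$ has Lipschitz constant $O(T^{1/2})$ on any fixed ball, while $\cF_0(0)$ stays bounded. For small $T$, it has a fixed point $\cU$.

For smoothness we use Angenent's parameter argument \cite{An}. For small $\theta\in\R^3$, let $T_\theta$ denote composition with $e^{\theta_1Z_1}e^{\theta_2Z_2}e^{\theta_3Z_3}$. The map $T_\theta\cF_0T_\theta^{-1}$ is defined by equations of the same form, with coefficients and data that depend smoothly on $\theta$. It is therefore smooth in $(\theta,\cU)$. By the implicit function theorem, its fixed point $T_\theta\cU$ is smooth in $\theta$. The fields $Z_1,Z_2,Z_3$ span the tangent planes of $\Gamma$. Hence $X|_\Gamma$ and $aq=-[\kappa A\na\Phi\cdot\nu]$ belong to $C([0,T];C^\infty(\Gamma))$.

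At each time, the Eulerian functions $\Phi$ and $(u,p)$ now solve elliptic transmission problems with smooth interface and data. They are piecewise smooth. Normalize $p$ and pull them back, locally in time, by a smooth extension of $X|_\Gamma$. They then depend smoothly on $(t,X|_\Gamma,aq)$. The equations
$$\p_tX=u\circ X,\qquad\p_t(aq)=a[\sigma\p_\n\Phi]\circ X\qquad\text{on }\Gamma$$
give smoothness in time by induction. The flow of $u$ is then smooth up to the boundary in each phase.
\end{proof}

\end{document}
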